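\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Isom}{Isom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Ricci flow singularities and Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies how the continuous symmetries of a Ricci flow appear in its finite time singularities, in every dimension and with no sign condition on the curvature. We
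\begin{itemize}[leftmargin=*]
\item show that on the universal cover of a closed $n$-manifold every singularity model splits off $\R^k$, where $k$ is the non-compact dimension of the isometry group, and deduce long-time existence for $k\geq n-2$ with one topological exception;
\item show that the orbits of a compact isometry group also split off, unless they shrink at almost the curvature scale;
\item prove that a Killing field of sublinear polynomial growth on a non-collapsed ancient Ricci flow is parallel.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

A \emph{cocompact Ricci flow} consists of a complete connected Riemannian manifold $(M^n,g_0)$ whose isometry group acts cocompactly, together with the maximal solution $g_t$, $t\in[0,T)$, of
\begin{equation}
\partial_tg_t=-2\Ric(g_t)
\end{equation}
that has bounded curvature on compact time intervals. The main examples are flows on closed manifolds and their lifts to universal covers. By uniqueness \cite{ChenZhu}, every isometry of $g_0$ preserves all $g_t$. When $T<\infty$, a \emph{singularity model} is a complete connected smooth pointed limit $(M_\infty,g_{\infty,t},x_\infty)$, $t\leq0$, of rescalings
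\begin{equation}\label{e:rescale}
(M,\;Q_i\,g_{t_i+t/Q_i},\;x_i),\qquad t_i\to T,\quad Q_i\to\infty .
\end{equation}

A flow with symmetry reduces to a coupled system on the orbit space, for a metric, a connection and a family of metrics on the orbits. The basic problem in the singularity analysis of this system is whether the last two fields disappear under blow-up, so that the singularities are those of the ordinary Ricci flow in lower dimension. Our main result settles this for all non-compact directions of the group. For a connected Lie group $G$ with maximal compact subgroup $H$, put $k(G)=\dim G-\dim H$.

\begin{theorem}\label{t:main}
Let $(M,g_t)$ be a cocompact Ricci flow with $T<\infty$, and let $G\subset\Isom(M,g_0)$ be a closed connected subgroup. Then every singularity model is the product of the static Euclidean space $\R^{k(G)}$ and an ancient Ricci flow.
\end{theorem}

The action need not be free or polar, $G$ need not be abelian or unimodular, and the blow-up rate is arbitrary. When $k(G)$ is close to $n$ this leaves very few possibilities.

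\begin{corollary}\label{c:low}
Let $(X^n,g_0)$ be closed, let $G$ be a closed connected group of isometries of the universal cover $\widetilde X$, and let $k=k(G)$.
\begin{enumerate}
\item If $k\geq n-1$, the Ricci flow starting at $g_0$ exists for all time.
\item If $k=n-2$, the same holds unless $\widetilde X$ is diffeomorphic to $\R^{n-2}\times S^2$.
\item If $k=n-3$, every non-flat singularity model of the flow on $\widetilde X$ with bounded curvature is the product of $\R^{n-3}$ and a three-dimensional $\kappa$-solution.
\end{enumerate}
\end{corollary}

The solutions in (3) are classified in \cite{Brendle,BDS}. Up to finite quotients they are the round sphere, the round cylinder, the Bryant soliton and Perelman's compact solution.

We turn next to a compact group $G$, whose orbits may shrink. Fix an inner product on its Lie algebra $\mathfrak g$, and let $\ell_k(x,t)$ be the $k$-th largest singular value of the evaluation map $\mathfrak g\to(T_xM,g_t)$. Write $P(x,t,r)=B_{g_t}(x,r)\times[t-r^2,t]$.

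\begin{theorem}\label{t:compact}
Let $(M,g_t)$ be a Ricci flow on a closed manifold with $T<\infty$, invariant under a compact Lie group $G$.
\begin{enumerate}
\item For every $K\in\mathfrak g$ and $\epsilon>0$ there is $C$ such that $|\nabla K|(x,t)\leq Cr^{-\epsilon}$ whenever $t\geq\max(T/2,r^2)$ and $|\Rm|\leq r^{-2}$ on $P(x,t,r)$.
\item If $\ell_k(x_i,t_i)\geq Q_i^{-1/2+\delta}$ for some $\delta>0$, then every singularity model obtained from \eqref{e:rescale} splits off $\R^k$.
\end{enumerate}
\end{theorem}

Scaling alone gives only $Cr^{-1}$ in (1). The Hopf action on a shrinking round $S^3$ shows that the exponent $-1/2$ in (2) is optimal.

The last result is the corresponding Liouville theorem. Here $\nu_\tau$ is the conjugate heat kernel measure at time $-\tau$ based at a fixed point at time $0$, and $\W(\tau)$ is its Perelman entropy (see Section \ref{s:setup}).

\begin{theorem}\label{t:ancient}
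Let $(M,g_t)_{t\leq0}$ be a complete connected Ricci flow with bounded curvature on compact time intervals and with $\inf_\tau\W(\tau)>-\infty$. Let $K$ be a Killing field for all $g_t$ such that, for some $\delta>0$,
$$\liminf_{\tau\to\infty}\ \tau^{\delta-1}\int_M|K|^2\,d\nu_\tau<\infty .$$
Then $K$ is a parallel gradient field. If $K\neq0$, the flow splits off a line.
\end{theorem}

Ricci flows with local torus symmetry over a circle were studied in dimension three in \cite{CIJ,HI}. Lott \cite{Lott} developed the reduction for abelian groups in general and found monotone quantities for the long-time analysis. In the evolution of his reduced shrinker entropy, the one relevant to blow-ups, the curvature of the connection enters with the unfavourable sign. Long-time existence, together with asymptotics that we do not address, was proved by Lott and \v Se\v sum \cite{LS} for three-dimensional warped products over aspherical surfaces and for torus bundles over a circle. Gindi and Streets \cite{GS} treated four-manifolds with three-dimensional nilpotent symmetry. In these cases the connection is flat. For homogeneous flows, Corollary \ref{c:low}(1) goes back to Lafuente \cite{Laf}, and the singularities were described by B\"ohm \cite{Bohm}.

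We do not use the reduced equations. Instead we regard a Killing field as a solution of the Hodge heat equation and prove a dimension-free monotonicity formula for its distance to the exact forms (Proposition \ref{p:mono}). The closest precedent is the theorem of Chiu \cite{Chiu} that harmonic $1$-forms of sublinear growth on Ricci-flat manifolds with maximal volume growth are exact. The idea of working modulo exact forms appears there, in an argument with tangent cones. The Bochner identity that we use is familiar on shrinking solitons; see \cite{CM}. We control its error term directly, using Perelman's entropy \cite{Per} and the logarithmic Sobolev inequality of Hein and Naber \cite{HN}. To keep non-compact orbits from shrinking we use Bamler's heat kernel estimates \cite{Bam1}, which he applied to deck transformations in \cite{Bam2}. For homologically non-trivial loops a lower length bound of this kind is due to Ilmanen and Knopf \cite{IK}.

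\section{Analytic set-up}\label{s:setup}

Throughout this section $(M^n,g_t)$, $t\in[t_0-\tau_0,t_0]$, is a complete connected Ricci flow whose curvature and all its derivatives are bounded. We fix $x_0\in M$ and write $\tau=t_0-t$ and $\Box=\partial_t-\Delta$.

\subsection{Conjugate heat kernels}
Let $d\nu_\tau=(4\pi\tau)^{-n/2}e^{-f}dg_{t_0-\tau}$ be the conjugate heat kernel measure based at $(x_0,t_0)$, and let $\|\cdot\|_\tau$ be the norm of $L^2(g_{t_0-\tau},\nu_\tau)$. The $\nu_\tau$ are probability measures with Gaussian tails \cite{CTY}, and they tend to $\nu_0=\delta_{x_0}$ as $\tau\to0$. For compactly supported $u$ they satisfy
\begin{equation}\label{e:dual}
\frac{d}{dt}\int u\,d\nu_{t_0-t}=\int\Box u\,d\nu_{t_0-t}.
\end{equation}
We need three known results. For their validity on complete flows of bounded curvature, see \cite{CTY,HN} and the appendix of \cite{Bam2}.

\begin{itemize}[leftmargin=*]
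\item (Entropy \cite{Per}.) Put $\W(\tau)=\int(\tau(|\nabla f|^2+R)+f-n)\,d\nu_\tau$ and $E=\Ric+\nabla^2f-\frac1{2\tau}g$. Then, with $\mu$ denoting Perelman's $\mu$-functional,
\begin{equation}\label{e:W}
\mu(g_{t_0-\tau},\tau)\leq\W(\tau)=-\int_0^\tau2s\,\|E\|_s^2\,ds .
\end{equation}

\item (Poincar\'e and logarithmic Sobolev inequalities \cite{HN}.) For $u\in W^{1,2}(\nu_\tau)$ the variance of $u$ is at most $2\tau\|\nabla u\|_\tau^2$. If $\|u\|_\tau=1$, then
\begin{equation}\label{e:LS}
\int u^2\log u^2\,d\nu_\tau\leq4\tau\|\nabla u\|_\tau^2 .
\end{equation}

\item (Concentration \cite[Sections 2 and 3]{Bam1}.) There are a dimensional constant $H_n$ and a point $z$, called a \emph{center} of $\nu_\tau$, such that with $d=d_{g_{t_0-\tau}}(z,\cdot)$,
\begin{equation}\label{e:center}
\int d^2\,d\nu_\tau\leq H_n\tau,\qquad
\nu_\tau\{d\geq r\}\leq2\exp\Big(-\frac{(r-\sqrt{2H_n\tau})_+^2}{8\tau}\Big).
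\end{equation}
If $\nu'_\tau$ is based at $(x_0',t_0)$, the $1$-Wasserstein distance between $\nu_\tau$ and $\nu'_\tau$ is at most $d_{g_{t_0}}(x_0,x_0')$. So their centers $z,z'$ satisfy
\begin{equation}\label{e:displace}
d_{g_{t_0-\tau}}(z,z')\leq d_{g_{t_0}}(x_0,x_0')+2\sqrt{H_n\tau}.
\end{equation}
\end{itemize}

Our cut-off functions have the form $\chi_\rho=\phi(d_{g_t}(x_0,\cdot)/\rho)$, where $\phi$ is smooth and non-increasing, with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[1,\infty)$. By \cite[Lemma 8.3]{Per}, if $\Ric\leq(n-1)a^{-2}$ on $B_{g_t}(x_0,a)$, then $\Box d_{g_t}(x_0,\cdot)\geq-2(n-1)/a$ outside this ball. Hence for $\rho\geq2a$ we have, in the sense of distributions,
\begin{equation}\label{e:cutoff}
|\nabla\chi_\rho|^2\leq\frac{C_n}{\rho^2},\qquad \Box\chi_\rho\leq\frac{C_n}{a\rho}.
\end{equation}

\subsection{Caloric $1$-forms}

\begin{definition}[Caloric $1$-form]
A caloric $1$-form is a smooth family of $1$-forms $\alpha$ such that $\|\alpha\|_\tau$ is bounded on $[0,\tau_0]$ and
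\begin{equation}\label{e:hodge}
\partial_t\alpha=-(dd^*+d^*d)\alpha=\Delta\alpha-\Ric(\alpha).
\end{equation}
\end{definition}

If $y$ solves the heat equation and has bounded gradient, then $dy$ is caloric. If $K$ is a Killing field for all $g_t$, then $K^\flat=g_t(K,\cdot)$ is caloric as well. Indeed $\Delta K=-\Ric(K)$, so both sides of \eqref{e:hodge} equal $-2\Ric(K)$. Moreover $K$ is a Jacobi field along every geodesic, so on each time slice
\begin{equation}\label{e:growth}
|K|(x)\leq(|K|+|\nabla K|)(z)\,e^{Cd(z,x)},
\end{equation}
with $C$ depending only on the curvature bound. The Gaussian tails then bound $\|K\|_\tau$.

\begin{lemma}\label{l:energy}
For a caloric $1$-form $\alpha$ and $0\leq\sigma<\tau\leq\tau_0$,
$$\|\alpha\|_\sigma^2+2\int_\sigma^\tau\|\nabla\alpha\|_s^2\,ds\leq\|\alpha\|_\tau^2 .$$
In particular $|\alpha|(x_0,t_0)\leq\|\alpha\|_\tau$.
\end{lemma}

\begin{proof}
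The Ricci term in \eqref{e:hodge} cancels the variation of the metric, so $\Box|\alpha|^2=-2|\nabla\alpha|^2$. By \eqref{e:cutoff} and Young's inequality, for $\theta>0$ and large $\rho$,
$$\Box(\chi_\rho^2|\alpha|^2)\leq-(2-\theta)\chi_\rho^2|\nabla\alpha|^2+C_\theta\,\rho^{-1}|\alpha|^2 .$$
Apply \eqref{e:dual}, let $\rho\to\infty$, and then let $\theta\to0$.
\end{proof}

\begin{definition}[Coexact energy]
The coexact energy of a caloric $1$-form $\alpha$ is
$$e(\tau)=\inf_{y\in C_c^\infty(M)}\|\alpha-dy\|_\tau^2,\qquad 0<\tau\leq\tau_0 .$$
\end{definition}

The next lemma justifies differentiating $e$. We postpone its proof to Appendix \ref{a:proof}.

\begin{lemma}\label{l:derivative}
For each $\tau$ there is a smooth function $y$ such that $\beta=\alpha-dy$ satisfies
$$\|\beta\|_\tau^2=e(\tau),\qquad \operatorname{div}_f\beta:=\operatorname{div}\beta-\beta(\nabla f)=0 .$$
The function $e$ is non-decreasing, and $e'(\tau)\geq2\|\nabla\beta\|_\tau^2$ wherever $e$ is differentiable.
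\end{lemma}

For a Killing field, the coexact energy controls the covariant derivative.

\begin{lemma}\label{l:killing}
Let $K$ be a Killing field for all $g_t$, and let $e$ be the coexact energy of $K^\flat$. Then
\begin{equation}\label{e:integral}
2\int_0^\tau\|\nabla K\|_s^2\,ds\leq e(\tau).
\end{equation}
If $r^2\leq\tau_0$ and $|\Rm|\leq r^{-2}$ on $P(x_0,t_0,r)$, then
\begin{equation}\label{e:pointwise}
|\nabla K|^2(x_0,t_0)\leq C_nr^{-2}e(r^2).
\end{equation}
\end{lemma}

\begin{proof}
The tensor $\nabla K^\flat$ is skew and $\nabla^2y$ is symmetric, so $|\nabla\beta|\geq|\nabla K|$ in Lemma \ref{l:derivative}. Since $e$ is non-negative and non-decreasing, $e(\tau)\geq\int_0^\tau e'$. This gives \eqref{e:integral}.

For \eqref{e:pointwise} we rescale so that $r=1$. The $2$-form $\omega=dK^\flat=2\nabla K^\flat$ also solves the Hodge heat equation. Hence $\Box|\omega|^2\leq-2|\nabla\omega|^2+C_n|\omega|^2$ on $P(x_0,t_0,1)$. The metrics are uniformly equivalent on this set, so for a small dimensional constant $\rho$ the function $\chi_\rho$ is supported in it and \eqref{e:cutoff} holds with $a=\rho/2$. By Young's inequality, $u=(1-\tau)\chi_\rho^2|\omega|^2$ satisfies $\Box u\leq C_n|\omega|^2$. Integrating \eqref{e:dual} over $0<\tau<1$ gives $|\omega|^2(x_0,t_0)\leq C_n\int_0^1\|\omega\|_s^2\,ds$. Now use \eqref{e:integral}.
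\end{proof}

\section{Splitting of singularity models}

In this section we prove Theorem \ref{t:main}. The main ingredient is a monotonicity formula.

\begin{proposition}\label{p:mono}
In the setting of Section \ref{s:setup}, let $e$ be the coexact energy of a caloric $1$-form. For $0<\epsilon<1$ put $C_\epsilon=\epsilon^{-1}\exp(6/\epsilon)$. Then
$$\tau\longmapsto\frac{e(\tau)}{\tau^{1-\epsilon}}\,\exp\big(-C_\epsilon\W(\tau)\big)$$
is non-decreasing. In particular, if $\W(\tau_0)\geq-Y$, then
\begin{equation}\label{e:decay}
e(\tau)\leq\exp(C_\epsilon Y)\Big(\frac{\tau}{\tau_0}\Big)^{1-\epsilon}\|\alpha\|_{\tau_0}^2\qquad(0<\tau\leq\tau_0).
\end{equation}
\end{proposition}

Let us take this for granted for the moment. Let $(M,g_t)$ be a cocompact Ricci flow with $T<\infty$. The metric $g_0$ has bounded geometry, so its Sobolev inequality gives $Y$ such that $\mu(g_0,\tau)\geq-Y$ for all $\tau\leq T$. By \eqref{e:W}, the estimate \eqref{e:decay} holds at every base point $(x_0,t_0)$, with $\tau_0=t_0$ and with this same $Y$.

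Fix a singularity model $(M_\infty,g_{\infty,t},x_\infty)$ and a sequence \eqref{e:rescale} converging to it. Let $\nu^i$ be the conjugate heat kernel measure at time $0$ based at $(x_i,t_i)$.

\begin{lemma}\label{l:split}
Suppose that $K_i^1,\dots,K_i^k$ are Killing fields of $g_0$ which are $g_{t_i}$-orthonormal at $x_i$, and that for some $\delta\in(0,1)$ and all large $i$,
$$\int_M|K_i^a|_{g_0}^2\,d\nu^i\leq Q_i^{1-\delta}\qquad(1\leq a\leq k).$$
Then the singularity model is a product $\R^k\times N$. Along a subsequence, the fields $Q_i^{-1/2}K_i^a$ converge smoothly to the coordinate fields of $\R^k$.
\end{lemma}

\begin{proof}
Put $V_i^a=Q_i^{-1/2}K_i^a$. Its length in the rescaled flow equals the length of $K_i^a$ in the original one. Let $e_i^a$ be its coexact energy in the rescaled flow, based at $(x_i,0)$. We may assume $t_i\geq T/2$. By \eqref{e:decay} with $\epsilon=\delta/2$, for each fixed $\tau$,
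\begin{equation}\label{e:tozero}
e_i^a(\tau)\leq C\,(\tau/Q_i)^{1-\delta/2}\,Q_i^{1-\delta}\longrightarrow0 .
\end{equation}

The rescaled flows have uniformly bounded curvature on a fixed small parabolic neighborhood of $(x_i,0)$. So \eqref{e:pointwise} gives $|\nabla V_i^a|(x_i,0)\to0$. For a Killing field $V$, the pair $(V,\nabla V)$ solves a linear first order system whose coefficients are given by the curvature. Hence a subsequence of the $V_i^a$ converges smoothly on compact sets to vector fields $V^a$ on $M_\infty$. These are independent of time, Killing for all $g_{\infty,t}$, and orthonormal at $(x_\infty,0)$.

On each compact subset of $M_\infty\times(-\infty,0)$ the rescaled conjugate heat kernels have a uniform positive lower bound. This is because they dominate the Dirichlet kernels of a larger connected domain, and those converge to a positive limit. Therefore \eqref{e:integral} and \eqref{e:tozero} give $\nabla V^a=0$ for $t<0$, and by continuity for $t=0$. In particular $\Ric(V^a)=0$, so the forms $(V^a)^\flat$ do not depend on $t$.

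The same lower bound and \eqref{e:tozero} with $\tau=1$ show that $(V^a)^\flat$ is an $L^2_{\mathrm{loc}}$ limit of exact forms. By the Poincar\'e inequality on compact connected domains, $(V^a)^\flat=dy^a$ for a function $y^a$. Thus $y^1,\dots,y^k$ have the same parallel orthonormal gradients for all $g_{\infty,t}$. Their flows identify $M_\infty$ with $\R^k\times\{y^1=\dots=y^k=0\}$, isometrically for every $t$.
\end{proof}

It remains to find enough Killing fields whose length at $(x_i,t_i)$ does not tend to zero. Let $z_i$ be a center of $\nu^i$. Moving $x_i$ by an isometry of $g_0$ does not change the singularity model. So by cocompactness we may assume that $z_i$ converges to a point $z_\infty$.

Let $\mathfrak g$ be the Lie algebra of $G$, with a fixed norm $|\cdot|_{\mathfrak g}$. Define quadratic forms on $\mathfrak g$ by $q_i(K)=|K|^2(x_i,t_i)$. By Lemma \ref{l:energy}, \eqref{e:growth} and \eqref{e:center},
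\begin{equation}\label{e:forms}
q_i(K)\leq\int_M|K|_{g_0}^2\,d\nu^i\leq C|K|_{\mathfrak g}^2 ,
\end{equation}
with $C$ independent of $i$. After passing to a subsequence, $q_i$ converges to a non-negative quadratic form $q$.

\begin{lemma}\label{l:rank}
The rank of $q$ is at least $k(G)$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset G$ be the subgroup generated by $\exp(\ker q)$. Take $\gamma=\exp K_1\cdots\exp K_m\in\Gamma$, with $K_j\in\ker q$. A Killing field has constant length along its own orbits, so
$$d_{g_{t_i}}(x_i,\gamma x_i)\leq\sum_{j=1}^mq_i(K_j)^{1/2}\longrightarrow0 .$$
The point $\gamma z_i$ is a center of the measure based at $(\gamma x_i,t_i)$. Applying \eqref{e:displace} and letting $i\to\infty$, we obtain
$$d_{g_0}(z_\infty,\gamma z_\infty)\leq2\sqrt{H_nT}.$$
This bound does not depend on $\gamma$. A closed group of isometries acts properly, so the closure of $\Gamma$ is a compact subgroup of $G$. Its Lie algebra contains $\ker q$. Hence $\dim\ker q\leq\dim G-k(G)$.
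\end{proof}

Choose a subspace of $\mathfrak g$ of dimension $k(G)$ on which $q$ is positive definite, and for large $i$ choose a $q_i$-orthonormal basis of it. These bases are bounded in $\mathfrak g$. By \eqref{e:forms} they satisfy the hypothesis of Lemma \ref{l:split} with $\delta=1/2$. Theorem \ref{t:main} follows.

\medskip

We return to Proposition \ref{p:mono}. On a shrinking soliton, the Bochner formula gives $2\tau\|\nabla\beta\|_\tau^2\geq\|\beta\|_\tau^2$ when $\operatorname{div}_f\beta=0$. In general there is an error term $\int E(\beta,\beta)\,d\nu_\tau$, and the entropy controls $E$ only in $L^2$. We therefore test the formula against a truncation of $\beta$.

\begin{lemma}\label{l:gap}
Fix $\tau$ with $\|E\|_\tau<\infty$. Let $\beta$ be a smooth $1$-form with $\operatorname{div}_f\beta=0$ and $\|\beta\|_\tau<\infty$. Then
$$2\tau\|\nabla\beta\|_\tau^2\geq\big(1-\epsilon-2C_\epsilon\tau^2\|E\|_\tau^2\big)\|\beta\|_\tau^2 .$$
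\end{lemma}

\begin{proof}
We may assume that $\|\beta\|_\tau=1$ and $2\tau\|\nabla\beta\|_\tau^2\leq1$. Put
$$L=\exp(3/\epsilon),\qquad \eta=\min(1,L/|\beta|)\,\beta .$$
The radial retraction onto a ball is $1$-Lipschitz and commutes with orthogonal maps. So $|\eta|\leq L$ and $|\nabla\eta|\leq|\nabla\beta|$ almost everywhere.

Apply \eqref{e:LS} to $u=|\beta|$. By Kato's inequality, $\int u^2\log u^2\,d\nu_\tau\leq2$. Since $u^2\log u^2\geq-1$, we get $2\log L\int_{\{u>L\}}u^2\,d\nu_\tau\leq3$. Therefore
\begin{equation}\label{e:tail}
\int\langle\beta,\eta\rangle\,d\nu_\tau\geq\int_{\{u\leq L\}}u^2\,d\nu_\tau\geq1-\frac\epsilon2 .
\end{equation}

Commuting covariant derivatives gives
$$\nabla_j\nabla_i\beta_j-\nabla_jf\,\nabla_i\beta_j=\nabla_i(\operatorname{div}_f\beta)+(R_{ij}+\nabla_i\nabla_jf)\beta_j=\frac{\beta_i}{2\tau}+E_{ij}\beta_j .$$
Multiply by $\eta_i$ and integrate by parts against $\nu_\tau$. Cut-off functions with small gradient justify this, because $\eta$ is bounded and $\beta$, $\nabla\beta$, $E$ lie in $L^2(\nu_\tau)$. We find
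$$\frac1{2\tau}\int\langle\beta,\eta\rangle\,d\nu_\tau=-\int\nabla_i\beta_j\nabla_j\eta_i\,d\nu_\tau-\int E(\beta,\eta)\,d\nu_\tau\leq\|\nabla\beta\|_\tau^2+L\|E\|_\tau .$$
Together with \eqref{e:tail} this yields $2\tau\|\nabla\beta\|_\tau^2\geq1-\frac\epsilon2-2L\tau\|E\|_\tau$. Finally,
$$2L\tau\|E\|_\tau\leq\frac\epsilon2+\frac{2L^2}{\epsilon}\tau^2\|E\|_\tau^2,$$
and $L^2/\epsilon=C_\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mono}]
Let $0<a<b\leq\tau_0$. We may assume $e(a)>0$, so that $e>0$ on $[a,b]$. By Lemma \ref{l:derivative}, Lemma \ref{l:gap} and \eqref{e:W}, for almost every $\tau\in[a,b]$,
$$\frac{e'(\tau)}{e(\tau)}\geq\frac{1-\epsilon}{\tau}+C_\epsilon\W'(\tau).$$
The function $\log e$ is non-decreasing, so its increment is at least the integral of its derivative. Hence
$$\log\frac{e(b)}{e(a)}\geq(1-\epsilon)\log\frac ba+C_\epsilon\big(\W(b)-\W(a)\big),$$
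which is the asserted monotonicity. Since $\W\leq0$ and $e(\tau_0)\leq\|\alpha\|_{\tau_0}^2$, we obtain \eqref{e:decay}.
\end{proof}

\section{Applications}

\subsection{Long-time existence}

\begin{proof}[Proof of Corollary \ref{c:low}]
Suppose that $T<\infty$, and lift the flow to $M=\widetilde X$. Rescale at points $(x_i,t_i)$ where $|\Rm|$ attains its maximum over $M\times[0,t_i]$. Perelman's non-collapsing theorem and Hamilton's compactness theorem give a non-flat singularity model with bounded curvature; see \cite[Theorem 26.2 and Appendix E]{KL}. Every such model is $\kappa$-noncollapsed at all scales for some $\kappa>0$. By Theorem \ref{t:main} it has the form $\R^k\times N$. The factor $N$ is non-flat, so $n-k\geq2$. This proves (1).

If $n-k\leq3$, then $N$ has non-negative sectional curvature \cite{Chen}, so it is a $\kappa$-solution. This proves (3).

If $n-k=2$, then $N$ is a round $S^2$ or $\R P^2$ \cite[Section 11.3]{Per}. Let $\Sigma_i\subset M$ be the image of $\{0\}\times N$ under the embeddings that realize the convergence. By the last statement of Lemma \ref{l:split}, for large $i$ the tangent spaces of $\Sigma_i$ and of the $G$-orbits span $TM$ along $\Sigma_i$. So $G\cdot\Sigma_i$ is open. It is also closed, since $\Sigma_i$ is compact and the action is proper. Thus $M/G$ is compact.

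By Abels' theorem \cite{Abels}, a manifold with a proper action of a connected Lie group $G$ has the form $G\times_HS$, where $H$ is a maximal compact subgroup and $S$ is an $H$-invariant submanifold, and it is diffeomorphic to $\R^{k(G)}\times S$. Here $S/H=M/G$ is compact. So $S$ is a closed simply connected surface, which proves (2).
\end{proof}

\subsection{Compact isometry groups}

\begin{proof}[Proof of Theorem \ref{t:compact}]
We may assume that $\epsilon<1$ and $\delta<1$. For (1), take $(x,t)$ as the base point. Then \eqref{e:pointwise} and \eqref{e:decay} give
$$|\nabla K|^2(x,t)\leq C_n\exp(C_\epsilon Y)\,t^{\epsilon-1}r^{-2\epsilon}\max_M|K|_{g_0}^2 .$$
For (2), the definition of $\ell_k$ provides $K_i^1,\dots,K_i^k\in\mathfrak g$ that are orthonormal at $(x_i,t_i)$ and satisfy $|K_i^a|_{\mathfrak g}^2\leq Q_i^{1-2\delta}$. Hence $\max_M|K_i^a|_{g_0}^2\leq Q_i^{1-\delta}$ for large $i$, and Lemma \ref{l:split} applies.
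\end{proof}

When the orbits are hypersurfaces, it follows that their size controls the curvature.

\begin{corollary}
In the setting of Theorem \ref{t:compact}, suppose that $\dim G\geq n-1$. For every $\epsilon>0$ there is $C$ such that $|\Rm|\,\ell_{n-1}^{2+\epsilon}\leq C$ at each point $(x,t)$ where $|\Rm|$ attains its maximum over $M\times[0,t]$.
\end{corollary}

\begin{proof}
Otherwise there are such points $(x_i,t_i)$, with $Q_i=|\Rm|(x_i,t_i)$, at which $Q_i\ell_{n-1}^{2+\epsilon}\to\infty$. By Lemma \ref{l:energy} the function $\ell_{n-1}$ is bounded above, so $Q_i\to\infty$ and $t_i\to T$. A subsequence of \eqref{e:rescale} converges to a non-flat model. Since $\ell_{n-1}(x_i,t_i)\geq Q_i^{-1/(2+\epsilon)}$ for large $i$, this model splits off $\R^{n-1}$, which is a contradiction.
\end{proof}

\begin{example}
Suppose that a torus $T^k$ acts isometrically on a closed manifold $X$ and that the orbit map is injective on fundamental groups. A principal torus bundle over an aspherical manifold, with an arbitrary invariant metric, is of this kind. The action lifts to a proper action of $\R^k$ on $\widetilde X$ commuting with the deck group, so Corollary \ref{c:low} applies. In particular, every invariant flow on a principal torus bundle over an aspherical surface exists for all time.

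If $T<\infty$, we can use deck transformations to make the centers $z_i$ converge. Lemma \ref{l:rank} then shows that $\ell_k$ has a positive lower bound on $X\times[0,T)$. By Theorem \ref{t:compact}, the singularity models of the flow on $X$ itself split off $\R^k$. For a circle action of this kind on a four-manifold, every non-flat model with bounded curvature is therefore the product of a line and a three-dimensional $\kappa$-solution.
\end{example}

\subsection{Ancient solutions}

\begin{proof}[Proof of Theorem \ref{t:ancient}]
By Shi's derivative estimates, Section \ref{s:setup} applies on every interval $[-\tau_0,0]$. Choose $\tau_j\to\infty$ with $\|K\|_{\tau_j}^2\leq C\tau_j^{1-\delta}$, and choose $\epsilon<\min(\delta,1)$. Applying \eqref{e:decay} with $\tau_0=\tau_j$ and letting $j\to\infty$ gives $e(\tau)=0$ for every $\tau>0$. By Lemma \ref{l:derivative}, $K^\flat$ is exact at every negative time. Its covariant derivative is then both symmetric and skew, so it vanishes. The splitting follows as at the end of the proof of Lemma \ref{l:split}.
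\end{proof}

\begin{remark}
Rotations of static $\R^n$ show that one cannot take $\delta=0$. The bounded Killing fields on the cigar soliton and on the Taub--NUT metric show that the entropy bound is needed.
\end{remark}

\section{Further questions}

Two points are not settled here. First, the constant $C_\epsilon$ blows up as $\epsilon\to0$, so our argument does not reach the endpoint in Theorem \ref{t:compact}(1).

\begin{question}
Does $|\nabla K|$ stay bounded up to a finite singular time, for every Killing field $K$ of a Ricci flow on a closed manifold?
\end{question}

Second, Corollary \ref{c:low}(3) classifies smooth blow-up limits with bounded curvature. It does not show that every sequence of points with curvature tending to infinity has such a limit.

\begin{question}
When $k(G)=n-3$, does the analogue of Perelman's canonical neighborhood theorem hold, and can the flow be continued by equivariant surgery?
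\end{question}

\appendix

\section{Proof of Lemma \ref{l:derivative}}\label{a:proof}

Fix $\tau$, and let $\mathcal E_\tau$ be the closure of $dC_c^\infty(M)$ in $L^2(\nu_\tau)$. By the Poincar\'e inequality, every element of $\mathcal E_\tau$ is $dy$ for some $y\in W^{1,2}(\nu_\tau)$. Conversely, let $\psi_j$ be smooth compactly supported functions with $0\leq\psi_j\leq1$ and $|\nabla\psi_j|\leq1/j$, equal to $1$ on an exhaustion of $M$. Then $d(\psi_jy)\to dy$ in $L^2(\nu_\tau)$ for every $y\in W^{1,2}(\nu_\tau)$. Thus $\mathcal E_\tau=dW^{1,2}(\nu_\tau)$.

Let $dy$ be the orthogonal projection of $\alpha$ to $\mathcal E_\tau$, and put $\beta=\alpha-dy$. Then $\|\beta\|_\tau^2=e(\tau)$ and $\operatorname{div}_f\beta=0$ weakly. This is an elliptic equation for $y$ with smooth coefficients, so $y$ is smooth.

Let $y_j$ be the bounded solution of the heat equation with initial value $\psi_jy$ at time $t_0-\tau$. Its gradient is bounded. So $\beta_j=\alpha-dy_j$ is caloric on $[t_0-\tau,t_0]$, and $dy_j\in\mathcal E_\sigma$ for $0<\sigma<\tau$. By Lemma \ref{l:energy},
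\begin{equation}\label{e:app}
e(\sigma)+2\int_\sigma^\tau\|\nabla\beta_j\|_s^2\,ds\leq\|\beta_j\|_\tau^2\longrightarrow e(\tau).
\end{equation}
In particular $e$ is non-decreasing.

Lemma \ref{l:energy} also gives $\sup_{s\leq\tau}\|\beta_j-\beta_l\|_s\to0$ as $j,l\to\infty$. The conjugate heat kernel is positive, so $(\beta_j)$ is a Cauchy sequence in $L^2_{\mathrm{loc}}(M\times[t_0-\tau,t_0))$. On any fixed compact set, $\beta_j-\beta_l$ vanishes at the initial time once $j$ and $l$ are large. Local parabolic estimates up to the initial time then show that $\beta_j$ converges smoothly on compact subsets of $M\times[t_0-\tau,t_0)$. The limit $\hat\beta$ equals $\beta$ at time $t_0-\tau$.

For a compact set $\Omega\subset M$, \eqref{e:app} now gives
$$\frac{e(\tau)-e(\sigma)}{\tau-\sigma}\geq\frac{2}{\tau-\sigma}\int_\sigma^\tau\!\!\int_\Omega|\nabla\hat\beta|^2\,d\nu_s\,ds .$$
Let $\sigma\to\tau$, and then let $\Omega$ exhaust $M$. If $e$ is differentiable at $\tau$, we conclude that $e'(\tau)\geq2\|\nabla\beta\|_\tau^2$. \qed

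\end{document}
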